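# Normal surface singularities of multiplicity at most 6 are smoothable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every normal complex surface singularity of multiplicity at most $6$ is smoothable, and deduce that all components of its semiuniversal base space are smoothing components. The proof replaces a $6$-sheeted projection of the singularity by a family of $E_8$-bundles on the projective line with icosahedral symmetry. We also check, by a dimension count, that the bound $6$ cannot be raised.

## Introduction

Let $(X,x)$ be a germ of a normal complex surface; for short, we call it a *singularity*. Its local ring is Cohen–Macaulay, and its multiplicity $n$ is the degree of a general projection to $(\mathbf C^2,0)$. We say that $X$ is *smoothable* if it has a flat one-parameter deformation with nonsingular general fibre. We write $\mathrm{Def}(X)$ for the base of the semiuniversal deformation. An irreducible component of $\mathrm{Def}(X)$ with nonsingular general fibre is a *smoothing component*.

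Several classes of singularities are known to be smoothable (see the survey [G]). This holds for rational singularities ([A2]). It holds in embedding dimension at most $4$ ([S]), hence whenever $n\le3$. The structure theorem of [B–E] gives the same conclusion for Gorenstein singularities with $n\le5$.

In the other direction, Mumford ([M]) found non-smoothable cones over curves of large degree. Pinkham ([P]) proved that the cone over an elliptic normal curve of degree $n$ is smoothable if and only if $n\le9$, and Wahl ([W]) gave further obstructions. So the least multiplicity of a non-smoothable singularity lies between $4$ and $10$. As far as we know, its value has not been determined in the literature.

A natural way to smooth $X$ is to describe the projection by equations whose coefficients can be varied freely. Such descriptions exist for covers of degree $4$ and $5$ ([C–E], [C], [Bh]). They come from a series of prehomogeneous vector spaces which stops at degree $5$ ([W–Y]). Degree $6$ is also the degree in which the count of parameters becomes tight (Remark 4.4).

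Our purpose is to prove that all singularities with $n\le6$ are smoothable (Theorem 3.5). The essential case is $n=6$, and the others follow by adding trivial sheets. In place of a vector space of equations we use the smooth stack $\mathcal M$ of $E_8$-bundles on $\mathbf P^1$ that are equivariant for the icosahedral group. By theorems of Borovik and Lusztig, its general point has automorphism group $\mathfrak S_6$. A projection of $X$ then gives a map from a punctured surface to $\mathcal M$. The difficulty is that this map need not extend across the puncture. We deform it until it does, by Hecke modifications in the sense of [N–R] and [B–S], chosen so that the covers form a flat family.

Section 1 collects some facts about covers. In Section 2 we set up as much of the relation between sextic covers and $E_8$-bundles as we need, and treat the maps that extend. The modifications are carried out in Section 3. In Section 4 we show that the bound is optimal. The argument there is a dimension count of the kind used in [W], and is independent of Sections 2 and 3.

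## 1. Covers of degree $n$ of a smooth variety

A *cover of degree $n$* of a smooth variety $B$ is a finite flat morphism $Y\to B$ of degree $n$. Its discriminant is the divisor defined by the determinant of the trace form. We call the cover *simple* if it is generically étale and its discriminant is reduced. Near a general point of the discriminant, a simple cover is given, étale locally, by the algebra
$$\mathcal O_B[u]/(u^2-t)\times\mathcal O_B^{\,n-2},\tag{1}$$
where $t$ is an equation of the discriminant. Thus $Y$ is Cohen–Macaulay and regular in codimension $1$. It is therefore normal, and is determined by its étale part.

**Lemma 1.1.** *A fibre of the semiuniversal deformation of $X$ lies over a smoothing component if and only if all its singular points are smoothable. In particular, $X$ is smoothable if some deformation of $X$ has fibres, arbitrarily close to $X$, with only smoothable singular points.*

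*Proof.* By openness of versality (see [G]), a small representative of the semiuniversal family is versal for the multigerm of singular points of each fibre. So both conditions say that the fibre is a limit of nonsingular fibres. ∎

**Proposition 1.2.** *A singularity of multiplicity $n\le6$ is isomorphic to a germ of a simple cover of degree $6$ of a smooth algebraic surface.*

*Proof.* By [A1] we may assume that $X$ is an affine algebraic surface. Let $f=(f_1,f_2)$ be a general pair of polynomials of large degree vanishing at $x$. It generates a reduction of the maximal ideal. Hence, over an étale neighbourhood of $0\in\mathbf A^2$, it defines a cover of degree $n$.

Our polynomials separate $2$-jets at any two smooth points different from $x$. So $f$ has only finitely many critical points which are not folds, and only finitely many pairs of distinct critical points with the same image. The cover is therefore simple. Now add $6-n$ disjoint copies of the base. ∎

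**Lemma 1.3.** *Let $Y\to S$ be a simple cover of a smooth surface, whose discriminant has multiplicity at most $3$ at $s$. Then $Y$ has only hypersurface singularities over $s$; in particular they are smoothable.*

*Proof.* Restrict the cover to a general smooth curve through $s$. We get a reduced curve $Y'$, and the order of its discriminant is at least $2\delta$, where $\delta$ is the colength of $\mathcal O_{Y'}$ in its normalization over $s$. Hence $\delta\le1$, and $Y'$ has at worst a node or a cusp. So $Y$ has embedding dimension at most $3$. ∎

## 2. The case $n=6$

Let $G$ be the complex simple group of type $E_8$, with Lie algebra $\mathfrak g$. Recall that $G=\mathrm{Aut}(\mathfrak g)$. We number the simple affine roots $a_1,\dots,a_9$ so that $a_1,\dots,a_8$ form a chain and $a_9$ is joined to $a_6$. Removing $a_1$, $a_8$, $a_9$ or $a_5$ leaves a diagram of type $E_8$, $D_8$, $A_8$ or $A_4A_4$, respectively.

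### 2.1 The icosahedral subgroup

Let $H\simeq SL_2$ be a root subgroup of $G$, and let $\tau=-1\in H$. The centralizer of $\tau$ is $H\cdot E_7$. Let $\mathbf P^1$ be the space of lines in the standard representation of $H$, and let $\Gamma\subset H/\pm1$ be the icosahedral group.

Let $\sigma_7:SL_2\to E_7$ correspond to the nilpotent class $E_7(a_5)$. Its irreducible summands have dimensions $11^3,9^3,7^5,5^4,3^6$ on $\mathfrak e_7$ and $10,8^2,6^3,4^3$ on $\mathbf C^{56}$, where exponents denote multiplicities ([La]). Let $h\in H$ act on
$$\mathfrak g=\mathfrak e_7\oplus\mathfrak{sl}_2\oplus(\mathbf C^{56}\otimes\mathbf C^2)$$
through $h\,\sigma_7(h)$. Then all irreducible summands have odd dimension between $3$ and $11$. We obtain a homomorphism $\rho:\Gamma\to G$. Since $\Gamma$ has no invariant binary form of positive degree less than $12$, we have $\mathfrak g^\Gamma=0$.

We shall use the following two results.

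- Up to conjugacy, there is only one homomorphism $\mathfrak A_5\to G$ with finite centralizer. The images of the elements of order $2,3,5$ have centralizers of type $D_8$, $A_8$, $A_4A_4$ ([Lu], Thm. 4.5 and 1.10).
- $G$ contains a subgroup $\mathfrak A_5$ whose centralizer is $\mathfrak S_6$ ([Bo]; see also [L–S]).

Hence the centralizer $Z$ of $\rho(\Gamma)$ is isomorphic to $\mathfrak S_6$. It contains $\tau$. Since $\Gamma$ has trivial centralizer in $H/\pm1$,
$$\text{every element of } Z \text{ which commutes with }\tau\text{ lies in }E_7.\tag{2}$$

Fix $\ell_0\in\mathbf P^1$ with stabilizer of order $5$, and let $\gamma$ be the rotation by $2\pi/5$ around $\ell_0$. The centralizer of $\rho(\gamma)$ is $L\simeq(SL_5\times SL_5)/\mu_5$, and it contains $Z$. Let $\theta^\vee:\mathbf G_m\to H$ have weight $1$ on $\ell_0$ and weight $-1$ on the other line fixed by $\gamma$. This is a coroot for a maximal torus of $L$, and the root $\theta$ takes the value $e^{\pm2\pi i/5}$ on $\rho(\gamma)$.

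We may arrange that the $a_i$ with $i\ne5$ give the simple roots of $L$, and that $a_5$ takes the value $e^{2\pi i/5}$ on $\rho(\gamma)$. The roots with this value are the weights of $\mathbf C^5\otimes\Lambda^2\mathbf C^5$, so they form one orbit of the Weyl group of $L$. Hence $\theta$ is conjugate to $\pm a_5$ under this Weyl group. Now $a_5$ is joined to the chain $a_1,\dots,a_4$ only at its end. We can therefore identify the adjoint group of this factor of $L$ with $PGL_5$ so that the projection $q:L\to PGL_5$ satisfies
$$q(\theta^\vee(u)^{-1})=\mathrm{diag}(u,1,1,1,1).\tag{3}$$

**Lemma 2.2.** *There is an isomorphism $Z\simeq\mathfrak S_6$ under which $q|_Z$ is the projectivized standard representation and $\tau$ is a transposition.*

*Proof.* Since $H^2(\mathfrak S_6,\mu_5)=0$, the group $Z$ lifts to $SL_5\times SL_5$. A representation of $\mathfrak A_6$ of dimension $5$ is trivial, or irreducible and orthogonal.

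Suppose that $\mathfrak A_6$ maps trivially to the first factor. Then it acts irreducibly on the second $\mathbf C^5$, and it has no invariants in the second $\mathfrak{sl}_5$ or in $\Lambda^i\mathbf C^5$ for $1\le i\le4$. So $\mathfrak g^{\mathfrak A_6}$ is the first $\mathfrak{sl}_5$. The simple group $\Gamma$ acts on this space and $\gamma$ acts trivially, so all of $\Gamma$ acts trivially. This contradicts $\mathfrak g^\Gamma=0$.

Hence the first $\mathbf C^5$ is irreducible. Up to the sign character and an automorphism of $\mathfrak S_6$, it is the standard representation. By (3), the eigenspaces of $\tau=\theta^\vee(-1)$ have dimensions $1$ and $4$. The only involutions with this property are the transpositions. ∎

### 2.3 The stack $\mathcal M$

Let $\mathcal M$ be the stack of $\Gamma$-equivariant principal $G$-bundles on $\mathbf P^1$ such that the stabilizer $\Gamma_\ell$ of each point acts on the fibre by a homomorphism conjugate to $\rho|_{\Gamma_\ell}$. It is a smooth algebraic stack, locally of finite type. A bundle $P$ is equivalent to its bundle of Lie algebras $\mathrm{ad}\,P$. Put $H^i(P)=H^i(\mathbf P^1,\mathrm{ad}\,P)^\Gamma$. Then $H^0(P)$ is the Lie algebra of $\mathrm{Aut}\,P$, and $H^1(P)$ is the space of first order deformations.

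Given $\varphi:B\to\mathcal M$, the frames over $\ell_0$ in which $\gamma$ acts as $\rho(\gamma)$ form an $L$-torsor on $B$. By means of $q$ it defines a $\mathbf P^4$-bundle on $B$, which we denote by $\Pi(\varphi)$.

The trivial bundle with the action $\rho$ is rigid, with automorphism group $Z$. It defines an open substack $\mathcal M_0\simeq B\mathfrak S_6$. Thus a morphism $B\to\mathcal M_0$ is the same as an étale cover of degree $6$. By Lemma 2.2, $\Pi$ is then the projective bundle of the functions of trace zero.

We now add a divisor to $\mathcal M_0$. For $\ell\in\mathbf P^1$, filter $\mathfrak g$ by the weights of a coroot of $H$ which has weight $1$ on $\ell$. This gives subbundles $\mathfrak g^{\ge j}\subset\mathfrak g\otimes\mathcal O_{\mathbf P^1}$, which are equivariant for $H\cdot E_7$. Consider
$$\mathcal R=\sum_j u^{-j}\mathfrak g^{\ge j}[u]\subset\mathfrak g\otimes\mathcal O_{\mathbf P^1}[u,u^{-1}].$$
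Locally on $\mathbf P^1$ it is the transform of $\mathfrak g\otimes\mathcal O[u]$ by a coroot evaluated at $u^{-1}$. So it is an equivariant bundle of Lie algebras of type $E_8$.

The involution which acts by $\tau$ on $\mathfrak g$ and sends $u$ to $-u$ is trivial on $\mathcal R/u\mathcal R$. Hence $\mathcal R$ descends to the line with coordinate $t=u^2$, and defines $\kappa:\mathbf A^1\to\mathcal M$. Over $t\ne0$ this is the morphism to $\mathcal M_0$ given by the cover (1).

For $t=0$ the adjoint bundle is
$$\mathcal O(2)\oplus\mathcal O(1)^{56}\oplus\mathcal O^{134}\oplus\mathcal O(-1)^{56}\oplus\mathcal O(-2),$$
so $H^1$ has dimension $1$. The family is induced from the $H$-bundle generated by $u^{-1}\mathcal O(-1)$ and $u\,\mathcal O^2$. This is an extension of $\mathcal O(1)$ by $\mathcal O(-1)$ whose class is $t$ times that of the Euler sequence. Therefore the Kodaira–Spencer map is surjective, and $\kappa$ is smooth.

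Let $\mathcal M_1$ be the image of $\kappa$. It is open in $\mathcal M$, and it is the union of $\mathcal M_0$ and a divisor $\mathcal D$ such that $\kappa^*\mathcal D$ is defined by $t$.

**Proposition 2.4.** *Let $B$ be a smooth variety.*

*(a) Let $\varphi:B\to\mathcal M_1$ be such that $D=\varphi^*\mathcal D$ is a reduced divisor. Let $A$ be the normalization of $\mathcal O_B$ in the étale cover of $B-D$, and $A_0$ its part of trace zero. Then $A$ defines a simple cover with discriminant $D$, and $\Pi(\varphi)\simeq\mathbf P(A_0)$.*

*(b) Every simple cover of degree $6$ of $B$ with smooth discriminant is obtained in this way.*

*Proof.* (a) Étale locally, $\varphi$ factors through $\kappa$, so $A$ has the form (1). It remains to check, for $\varphi=\kappa$, that the isomorphism $\Pi\simeq\mathbf P(A_0)$ extends across $t=0$. We may pull back to the $u$-line, where the $\mathfrak S_6$-torsor is trivial. There $A_0$ is obtained from the trivial bundle by multiplying the $(-1)$-eigenspace of $\tau$ by $u$. The fibre of $\mathcal R$ at $\ell_0$ is obtained from the trivial one by applying $\theta^\vee(u)^{-1}$. By (3) the two modifications agree.

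(b) The cover defines a bundle of Lie algebras on $\mathbf P^1\times(B-D)$, where $D$ is the discriminant. Étale locally along $D$, the $\mathfrak S_6$-torsor is induced, by means of $\tau$, from a double cover $u^2=t$. So $\kappa$ gives an extension of the bundle across $D$. Two such descriptions differ, locally, by multiplying $u$ by a unit and by an element of $Z$ which commutes with $\tau$. By (2), neither changes $\mathcal R$. Hence the local extensions glue. ∎

From now on, $S$ is a smooth algebraic surface, $s\in S$, and $S^*=S-\{s\}$. We replace $S$ by an étale neighbourhood of $s$ whenever convenient.

Call $\varphi:S^*\to\mathcal M$ *admissible* if, near $s$, it maps into $\mathcal M_1$ and $\varphi^*\mathcal D$ is a reduced divisor. The normalization $X(\varphi)$ of $S$ in the corresponding cover is Cohen–Macaulay, so it is a simple cover of $S$. We say that $\varphi$ is *smoothable* if the points of $X(\varphi)$ over $s$ are. By Propositions 1.2 and 2.4(b), our task is to show that every admissible map is smoothable.

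An *allowed deformation* of $\varphi$ consists of

- a smooth morphism $B\to T$ to a smooth curve, with fibre $S$ over $0$;
- a closed subset $\Sigma\subset B$ with $\Sigma\cap S\subset\{s\}$;
- a morphism $\Phi:B-\Sigma\to\mathcal M$ extending $\varphi$, such that $\Pi(\Phi)$ extends to a $\mathbf P^4$-bundle on $B$.

We write $\Phi_t$ for the restriction of $\Phi$ to the fibre over $t$.

**Proposition 2.5.** *Let $\Phi$ be an allowed deformation of an admissible map $\varphi$. Then $\Phi_t$ is admissible at each point of $B$ close to $s$. If, for values of $t$ arbitrarily close to $0$, the map $\Phi_t$ is smoothable at all these points, then $\varphi$ is smoothable.*

*Proof.* Enlarge $\Sigma$ by the preimage of $\mathcal M-\mathcal M_1$. It still meets $S$ at most in $s$, so we may assume that it is quasi-finite over $T$. The divisor $\Phi^*\mathcal D$ extends to a divisor $D$ on $B$, whose restriction to $S$ is reduced. After shrinking $B$, the divisor $D$ and all its fibres over $T$ are reduced. This proves the first assertion.

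Let $A=\mathcal O_B\oplus A_0$ be the normalization of $\mathcal O_B$ in the cover defined by $\Phi$. It is a reflexive sheaf. Étale locally on $B$ we have $\Pi(\Phi)=\mathbf P(V)$ with $V$ free. By Proposition 2.4(a), $A_0$ is a twist of $V$ by a line bundle outside $\Sigma$. Since $\Sigma$ has codimension at least $2$, the sheaf $A_0$ is locally free on $B$.

So $A$ defines a cover of $B$ with discriminant $D$. Its restriction to each fibre is simple, hence equal to $X(\Phi_t)$. We have thus a flat deformation of $X(\varphi)$, and Lemma 1.1 applies. ∎

We shall need a numerical fact. For an equivariant vector bundle $V$ on $\mathbf P^1$, put $\chi(V)=\dim H^0(V)^\Gamma-\dim H^1(V)^\Gamma$.

**Lemma 2.6.** *The stack $\mathcal M$ has countably many isomorphism classes of complex points. For each such point $P$ we have $\dim H^0(P)=\dim H^1(P)$, and there is a homomorphism $\lambda:\mathbf G_m\to\mathrm{Aut}\,P$ whose weight spaces $V_j\subset\mathrm{ad}\,P$ are sums of copies of $\mathcal O(j)$. If $\lambda$ is nontrivial, then*
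$$\sum_jj^2\chi(V_j)<0.$$

*Proof.* By [Gr], the underlying bundle is induced from $\mathcal O(1)$ by a cocharacter. Its automorphisms which cover an element of $\Gamma$ form an algebraic group, and an equivariant structure is a homomorphism from $\Gamma$ to this group. Homomorphisms from a finite group are rigid, so the first assertion follows.

Consider the sections $\eta$ of $\mathrm{ad}\,P$ such that $\mathrm{ad}\,\eta$ acts as multiplication by $j$ on the Harder–Narasimhan quotient of slope $j$, for all $j$. By [Gr] they form a nonempty affine space, so one of them is $\Gamma$-invariant. Its eigenspaces give the grading $(V_j)$, and hence $\lambda$. The Killing form identifies $V_{-j}$ with $V_j^\vee$.

Let $V$ be an equivariant bundle of rank $r$. For $e=2,3,5$, let $r_e$ be the dimension of the invariants in the fibre at a point with stabilizer of order $e$. The invariant direct images of $V$ and $V^\vee$ on $\mathbf P^1/\Gamma$ are paired, and the determinant of the pairing vanishes to order $r-r_e$ at the corresponding branch point. By Riemann–Roch,
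$$\chi(V)+\chi(V^\vee)=-r+r_2+r_3+r_5.\tag{4}$$
(For constant bundles this is Serre's formula, [Lu], 1.3.) For $V=\mathrm{ad}\,P$ the right hand side is $-248+120+80+48=0$.

Normalize the invariant form on $\mathfrak g$ so that the coroots have square $2$. On a simple subalgebra generated by root spaces, with Coxeter number $h$, the Killing form of the subalgebra is $2h$ times this form. Apply (4) to $V_j$, multiply by $j^2$, and sum:
$$2\sum_jj^2\chi(V_j)=2(-30+14+9+5)(\lambda,\lambda)=-4(\lambda,\lambda).\qquad∎$$

**Proposition 2.7.** *An admissible map which extends to a morphism $\varphi:S\to\mathcal M$ is smoothable.*

*Proof.* 1) We first reduce to the case where $\varphi$ is smooth. Lift $\varphi$ to $\psi:S\to W$, where $W\to\mathcal M$ is a smooth chart, and choose an étale map $\epsilon:W\to\mathbf A^m$. The isomorphism classes of bundles divide $W$ into countably many smooth locally closed subvarieties $W_\alpha$. The normal space to $W_\alpha$ at a point representing $P$ is $H^1(P)$.

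Consider the smooth map
$$S\times W\to\mathbf A^m,\qquad(x,w)\mapsto\epsilon(w)-\epsilon(\psi(x)).$$
Its fibre over $0$ contains the graph of $\psi$ as an open subset. By generic smoothness, applied to each $S\times W_\alpha$, a very general fibre maps to $W$ transversally to all the $W_\alpha$. Such a fibre is smooth over $\mathcal M$. Restricting to a very general line through $0$, we get an allowed deformation, with $\Sigma=\emptyset$, such that $\Phi_t$ is smooth for all but countably many $t$. By Proposition 2.5 we may assume that $\varphi$ is smooth.

2) Put $P=\varphi(s)$ and $d=\dim H^1(P)$, so that $d\le2$. Cover $\mathbf P^1$ by two $\Gamma$-stable affine open sets. Represent a basis of $H^1(P)$ by invariant cocycles $\xi_i$ which are homogeneous for $\lambda$. Their weights are negative. Regluing $P$ by $\exp(\sum z_i\xi_i)$ gives a $\mathbf G_m$-equivariant miniversal family over $\mathbf A^d$. Formally at $s$, the map $\varphi$ is induced from it by a submersion.

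The cohomology of this family is computed by a graded map
$$H^0(P)\otimes\mathbf C[z_1,\dots,z_d]\to H^1(P)\otimes\mathbf C[z_1,\dots,z_d].$$
Its determinant $\delta$ vanishes exactly where $H^1\ne0$. So $\delta$ vanishes on $\mathcal D$ but not on $\mathcal M_0$. Hence $\delta\ne0$, and the reduced equation $f$ of the discriminant of $X(\varphi)$ divides $\delta$. If $d\le1$, the discriminant is smooth or empty.

3) Suppose $d=2$. Then $\lambda$ is nontrivial. Its weights on $H^0(P)$ are $0$ and some $j\ge0$. Its weights on $H^1(P)$ are $-j_1,-j_2$, with $0<j_1\le j_2$. Lemma 2.6 gives $j^2<j_1^2+j_2^2$, so $j<2j_2$.

Give $z_i$ the weight $j_i$. Then $\delta$ is homogeneous of weight $j+j_1+j_2$. Up to a unit, $f$ is therefore homogeneous of weight less than $j_1+3j_2$. Since $z_1^2$ does not divide $f$, it contains a monomial $z_2^k$ or $z_1z_2^k$. In the first case $k\le3$, and in the second $k\le2$.

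In all cases the discriminant has multiplicity at most $3$, and we conclude by Lemma 1.3. ∎

## 3. Modification at a point

Let $C=\mathbf P^1/\Gamma$. To modify bundles over one point of $C$, we use the language of parahoric torsors ([B–S]).

For a proper subset $J\subset\{1,\dots,9\}$, let $K_J\subset G(\mathbf C((z)))$ be the standard parahoric subgroup whose reductive quotient $L_J$ has the simple roots $a_i$, $i\in J$. For $p\in C$ put $v(p)=8,9,5$ if $p$ is the branch point of order $2,3,5$, and $v(p)=1$ otherwise. Let $I(p)$ be the complement of $v(p)$, and let $p_5$ be the branch point of order $5$.

By [B–S], Thm. 5.3.1, $\mathcal M$ is the stack of torsors under a Bruhat–Tits group scheme on $C$ whose parahoric subgroup at $p$ is $K_{I(p)}$. Under this equivalence, the $L_{I(p_5)}$-torsor is the $L$-torsor of 2.3.

Fix $p$, with local coordinate $z$. A *torsor of level $J$* over $B$ is a torsor on $C\times B$ under the group scheme obtained by putting $K_J$ at $p$. It defines an $L_J$-torsor on $B$. For $J'\subset J$, a torsor $Q'$ of level $J'$ induces a torsor $Q'_J$ of level $J$; we call $Q'$ a *reduction* of $Q'_J$. The reductions to level $J'$ of a torsor of level $J$ are the sections of an associated bundle on $B$, whose fibre is the flag variety $K_J/K_{J'}$ of $L_J$.

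A torsor on $S^*$ under a reductive group extends uniquely to $S$ ([CT–S], Thm. 6.13). So for $B=S^*$ these flag bundles extend to $S$. We say that a reduction is *regular* if the corresponding section extends to $S$. Regular reductions exist, after shrinking $S$.

We now measure how far a torsor $Q$ of level $J$ over $S^*$ is from extending. Let $x$ be a point of the facet $F_J$ of the closed alcove on which exactly the $a_i$, $i\in J$, vanish. For $r\in\mathbf R$, let $\mathfrak g_{x,r}\subset\mathfrak g((z))$ be the lattice of [M–P]. It is topologically spanned by the spaces $z^m\mathfrak g_\alpha$ with $\alpha(x)+m\ge r$, where $\alpha$ is a root or $0$. Define $\mathfrak g_{x,r+}$ by the strict inequality.

These lattices are stable under $K_J$. So $Q$ gives vector bundles $\mathcal A_r\supset\mathcal A_{r+}$ on $C^0\times S^*$, where $C^0$ is a neighbourhood of $p$, and $\mathcal A_{r+1}=z\mathcal A_r$. Let $M_r$ be the stalk at $(p,s)$ of the reflexive extension of $\mathcal A_r$. Let $E_r$ be the stalk at $s$ of the reflexive extension of the bundle $\mathcal A_r/\mathcal A_{r+}$ on $S^*$. It is a free module, and it contains $M_r/M_{r+}$ with finite colength. The *defect* of $Q$ is
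$$\Delta(Q)=\sum_{r\in\mathbf R/\mathbf Z}\mathrm{length}\ \mathrm{coker}(M_r\to E_r).$$

**Lemma 3.1.** *The defect does not depend on the choice of $x\in F_J$. If $Q'$ is a reduction of $Q$, then $\Delta(Q')\ge\Delta(Q)$, with equality if and only if the reduction is regular.*

*Proof.* Let $Q'$ have level $J'\subset J$, and take $x'\in F_{J'}$ close to $x$. The filtration for $x'$ refines the one for $x$. So it induces a filtration of each $\mathcal A_r/\mathcal A_{r+}$ by subbundles, and hence a filtration of $E_r$ by saturated submodules. The modules $M$ for $x'$ are the preimages of these submodules in $M_r$. The modules $E$ for $x'$ are the biduals of the quotients $\mathrm{gr}_iE_r$. By additivity of length,
$$\Delta_{x'}(Q')=\Delta_x(Q)+\sum_{r,i}\mathrm{length}\big((\mathrm{gr}_iE_r)^{\vee\vee}/\mathrm{gr}_iE_r\big).$$

If the reduction is regular, all the $\mathrm{gr}_iE_r$ are free and the last sum vanishes. Conversely, if it vanishes, the filtration of $E_0$ defines a morphism from $S$ to a flag bundle of $E_0$. But $E_0$ is the adjoint bundle of the $L_J$-torsor, and the filtration embeds $K_J/K_{J'}$ as a closed subvariety in a flag variety of $\mathrm{Lie}\,L_J$. So the reduction is regular.

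The case $J'=J$ shows that $\Delta_x(Q)$ is locally constant on the connected set $F_J$. ∎

For $\varphi:S^*\to\mathcal M$, let $\Delta_p(\varphi)$ be the defect at $p$ of the corresponding torsor of level $I(p)$. Put $\Delta(\varphi)=\sum_p\Delta_p(\varphi)$.

**Lemma 3.2.** *The number $\Delta(\varphi)$ is finite. If it is $0$, then $\varphi$ extends to $S$.*

*Proof.* Let $P$ be the bundle on $\mathbf P^1\times S^*$, and let $\mathcal A$ be the reflexive extension of $\mathrm{ad}\,P$ to $\mathbf P^1\times S$. It is locally free outside a finite set. If $p$ is not a branch point and $\mathcal A$ is locally free over $(p,s)$, then $\Delta_p(\varphi)=0$. This proves finiteness.

Suppose $\Delta_p(\varphi)=0$. Then each $M_r/zM_r$ is an iterated extension of free $\mathcal O_{S,s}$-modules, so $M_r$ is free. Let $e$ be the ramification index over $p$. Étale locally at $(p,s)$, the direct image of $\mathcal A$ on $C\times S$ splits, according to the characters of the stabilizer, into copies of the $M_{j/e}$. Hence $\mathcal A$ is Cohen–Macaulay, and so locally free, over $(p,s)$.

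If this holds for all $p$, the bracket and the action of $\Gamma$ extend to the vector bundle $\mathcal A$. The Killing form is nondegenerate outside codimension $2$, hence everywhere. Semisimple Lie algebras are rigid, so $\mathcal A$ defines the required extension. ∎

The next step is to find a modification which lowers the defect. We work with the Iwahori subgroup $K=K_\emptyset$. Let $f_1,\dots,f_9$ be the negative Chevalley generators of $\mathfrak g[z,z^{-1}]$, and let $\mathfrak n_k$ be the sum of the affine root spaces of height $k$. Let $N_k\subset K$ be the pro-unipotent normal subgroup with Lie algebra $\prod_{i\ge k}\mathfrak n_i$.

Let $U$ be the punctured spectrum of the henselization of $\mathcal O_{S,s}$. A torsor $Q$ of level $\emptyset$ over $S^*$ gives a $K/N_k$-torsor on $U$ for each $k\ge1$. Define its *height* $\mathrm{ht}(Q)$ as the supremum of the $k$ for which this torsor is trivial. Since $K/N_1$ is a torus, $\mathrm{ht}(Q)\ge1$.

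**Lemma 3.3.** *Let $Q$ be a torsor of level $\emptyset$ over $S^*$.*

*(a) If $\mathrm{ht}(Q)=\infty$, then $\Delta(Q)=0$.*

*(b) If $\mathrm{ht}(Q)=1$, then for some $i$ the reduction $Q$ of $Q_{\{i\}}$ is not regular.*

*(c) If $1<\mathrm{ht}(Q)<\infty$, then for some $i$ the $\mathbf P^1$-bundle of $Q_{\{i\}}$ has a section over $S\times\mathbf A^1$ such that the corresponding reductions $Q^t$ satisfy $Q^0=Q$, and $\mathrm{ht}(Q^t)<\mathrm{ht}(Q)$ for all but finitely many $t$.*

*Proof.* (a) We pass to the henselization of $S$. Let $\Omega$ be the punctured spectrum of the $3$-dimensional local ring at $(p,s)$. The module $M_r$ is locally free on $\Omega$. By local duality $H^1(\Omega,M_r)$ has finite length, so it is killed by $z^{m-1}$ for some $m$.

For large $k$, the group $N_k$ acts trivially on $\mathfrak g_{x,r}/z^m\mathfrak g_{x,r}$. So on $U$ the map $\mathcal A_r/z^m\mathcal A_r\to\mathcal A_r/\mathcal A_{r+}$ is a constant surjection of trivial bundles. Every element of $E_r$ therefore lifts to a section $y$ of $\mathcal A_r/z^m\mathcal A_r$. The obstruction in $H^1(\Omega,M_r)$ to lifting $y$ mod $z$ to $M_r$ is $z^{m-1}$ times the obstruction to lifting $y$. It vanishes, so $M_r\to E_r$ is onto.

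Now let $k=\mathrm{ht}(Q)$ be finite. Let $x_1,x_2$ be local coordinates at $s$, and let $U_1,U_2\subset U$ be the affine open sets where they are invertible. Trivialize the $K/N_k$-torsor. Torsors under unipotent groups are trivial on affine schemes, so the torsor on $U$ is given by one transition function
$$c=\exp(\xi_k+\xi_{k+1}+\cdots),\qquad\xi_j\in\mathfrak n_j\otimes\mathcal O(U_1\cap U_2).$$

Every morphism $U\to K/N_k$ lifts to $K/N_{k+1}$. Hence a transition function of this form gives height exactly $k$ if and only if the class of $\xi_k$ in $\mathfrak n_k\otimes H^1(U,\mathcal O)$ is nonzero. The monomials $x_1^{-a}x_2^{-b}$, $a,b>0$, give a basis of $H^1(U,\mathcal O)$. We may assume that $\xi_k$ is a nonzero linear combination of them, with coefficients in $\mathfrak n_k$.

(b) If $k=1$, the component of $\xi_1$ along some $a_i$ is nonzero. The induced torsor under the Borel subgroup of $L_{\{i\}}$ is then nontrivial on $U$. So it does not extend across $s$.

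(c) The $f_i$ generate a subalgebra containing $z^{-1}\mathfrak g$, whose centralizer is zero. So $[f_i,\xi_k]\ne0$ for some $i$. Since $k\ge2$, the function $c$ takes values in the pro-unipotent radical of $K_{\{i\}}$. Our trivializations on $U_1$ and $U_2$ therefore give a trivialization of the $L_{\{i\}}$-torsor on $U$, and hence on $S$, after shrinking.

Let $Q^t$ be given by the constant section $\exp(-tf_i)K$ of $K_{\{i\}}/K=\mathbf P^1$. Its transition function is $\exp(tf_i)\,c\,\exp(-tf_i)$, which still lies in the pro-unipotent radical. We have $(\mathrm{ad}f_i)^3=0$. So its logarithm has no term of height less than $k-2$, and its terms of height $k-2$ and $k-1$ are
$$\tfrac{t^2}2(\mathrm{ad}f_i)^2\xi_k\qquad\text{and}\qquad t[f_i,\xi_k]+\tfrac{t^2}2(\mathrm{ad}f_i)^2\xi_{k+1}.$$
If the first is nonzero, so is its cohomology class, by the choice of $\xi_k$; then $\mathrm{ht}(Q^t)=k-2$. Otherwise, the class of the second is a nonzero polynomial in $t$, and $\mathrm{ht}(Q^t)=k-1$ for almost all $t$. ∎

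**Proposition 3.4.** *Every admissible map $\varphi:S^*\to\mathcal M$ is smoothable.*

*Proof.* We use induction on $\Delta(\varphi)$. The case $\Delta(\varphi)=0$ follows from Lemma 3.2 and Proposition 2.7. Let $N>0$, and assume the result for all smaller values. It suffices to prove the following statement.

$(*)$ *Let $\varphi$ be admissible. Suppose that at some point $p$ it has a reduction $Q$ of level $\emptyset$ with*
$$\Delta(Q)>0\qquad\text{and}\qquad\Delta(Q)+\sum_{p'\ne p}\Delta_{p'}(\varphi)\le N.$$
*Then $\varphi$ is smoothable.*

Indeed, if $\Delta(\varphi)=N$, we can take for $Q$ a regular reduction at a point where $\Delta_p(\varphi)>0$.

The height of $Q$ is finite by Lemma 3.3(a), and we prove $(*)$ by induction on it. Put $v=v(p)$. If $p=p_5$, put $J=\{1,\dots,6\}$ and $r=5$. Otherwise let $J$ consist of $v$ and one adjacent node, and put $r=1$. In both cases $J$ has type $A_{r+1}$. If $J'=J-\{v\}$, then $K_J/K_{J'}$ is the Grassmannian of $r$-planes in $\mathbf C^{r+2}$. There are three cases.

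1) Suppose that $Q$ is not a regular reduction of $Q_{I(p)}$. Then $\Delta(\varphi)<N$ by Lemma 3.1, and we are done.

2) Suppose that $Q$ is not a regular reduction of $Q_J$, so that $\Delta(Q_J)<\Delta(Q)$. Trivialize the $L_J$-torsor on $S$. The reduction $Q_{J'}$ of $Q_J$ is a subbundle of rank $r$ of $\mathcal O_{S^*}^{\,r+2}$. Its reflexive extension is free near $s$, so it is the image of an $(r+2)\times r$ matrix $\mu$ of functions on $S$.

The matrices of rank less than $r$ have codimension $3$. For a general constant matrix $\mu_1$, the matrix $\mu+t\mu_1$ therefore drops rank at only finitely many points of $S\times(\mathbf A^1-0)$. Remove the corresponding values of $t$ from $\mathbf A^1$, and call the result $T$. The image of $\mu+t\mu_1$ gives a family of reductions $R^t$ of $Q_J$ to level $J'$. Since $J'\subset I(p)$, it induces $\Phi:S^*\times T\to\mathcal M$ with $\Phi_0=\varphi$.

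This deformation is allowed. If $p\ne p_5$, then $\Pi(\Phi)$ is independent of $t$. If $p=p_5$, then $\Pi(\Phi)$ is the projective bundle of the image of $\mu+t\mu_1$, or its dual, and this image is a trivial bundle.

For $t\ne0$ the reduction $R^t$ is regular. So at the point $s$ we have
$$\Delta_p(\Phi_t)\le\Delta(R^t)=\Delta(Q_J)<\Delta(Q).$$
The defects at the points $p'\ne p$ have not changed. Hence $\Delta(\Phi_t)<N$, and $\Phi_t$ is smoothable at $s$ for small $t\ne0$. At the other points near $s$ it is a morphism, so it is smoothable by Proposition 2.7. We conclude by Proposition 2.5.

3) Suppose that $Q$ is a regular reduction of both $Q_{I(p)}$ and $Q_J$. Each node $i$ belongs to $I(p)$ or to $J$. By Lemma 3.1 we get $\Delta(Q_{\{i\}})=\Delta(Q)$, so $Q$ is a regular reduction of every $Q_{\{i\}}$. By Lemma 3.3(b), $\mathrm{ht}(Q)>1$.

Take $i$ and $Q^t$ as in Lemma 3.3(c), and let $\Phi:S^*\times\mathbf A^1\to\mathcal M$ be the induced map. The reductions $Q^t$ are regular, so $\Delta(Q^t)=\Delta(Q_{\{i\}})=\Delta(Q)$.

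This deformation is also allowed. If $p\ne p_5$ or $i\ne v$, then $\Pi(\Phi)$ is independent of $t$. Suppose $p=p_5$ and $i=5$. Since $Q$ is a regular reduction of $Q_J$, it is a complete flag of subbundles $V_1\subset\dots\subset V_6$ of $\mathcal O_S^7$, defined on all of $S$. The $\mathbf P^1$-bundle of $Q_{\{5\}}$ is $\mathbf P(V_6/V_4)$. So the family $Q^t$ replaces $V_5$ by a subbundle of rank $5$ defined on all of $S\times\mathbf A^1$, and this extends $\Pi(\Phi)$.

For small $t\ne0$ we have $\mathrm{ht}(Q^t)<\mathrm{ht}(Q)$, so $\Phi_t$ is smoothable at $s$ by the induction on the height. We conclude as in 2). ∎

Propositions 1.2, 2.4(b) and 3.4 together give our main result.

**Theorem 3.5.** *Every normal complex surface singularity of multiplicity at most $6$ is smoothable.*

Normality is an open condition, and a projection of degree $n$ extends to any deformation. So the nearby fibres of such a singularity are again normal, of multiplicity at most $6$. Lemma 1.1 gives the following consequence.

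**Corollary 3.6.** *If $X$ has multiplicity at most $6$, every irreducible component of $\mathrm{Def}(X)$ is a smoothing component.*

## 4. Singularities of multiplicity $7$

We now check that Theorem 3.5 is optimal. The notation of Sections 2 and 3 is no longer needed.

Let $e$ be a large multiple of $7$. Let $f:C\to\mathbf P^1$ be a general simply branched cover of degree $7$ with $12e$ branch points, so that $C$ has genus $6e-6$. By [C–E] we have $f_*\mathcal O_C=\mathcal O\oplus E^\vee$ and $f_*\omega_f=\mathcal O\oplus E$, and there is an exact sequence
$$0\to F\to\mathrm{Sym}^2E\to f_*\omega_f^{2}\to0,\tag{5}$$
where $F$ has rank $14$ and degree $24e$. For a general cover, $E$ is balanced ([Ba]), and so is $F$ when the genus is at least $24$ ([B–P], Main Theorem). Thus $E=\mathcal O(e)^6$ and $F=\mathcal O(12e/7)^{14}$.

Put $L=f^*\mathcal O(1)$, and let $X=\mathrm{Spec}\bigoplus_kH^0(C,L^k)$. This is a normal cone, and a cover of degree $7$ of $\mathbf A^2$. It is resolved by the total space $Y$ of $L^{-1}$, and
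$$p_g=h^1(\mathcal O_Y)=\sum_{k\ge0}h^1(L^k)=3e(e-1).$$
Let $\mathcal T$ be the bundle on $C$ of $\mathbf G_m$-invariant vector fields on $X-\{0\}$. It is an extension of $\Theta_C$ by $\mathcal O_C$, and $H^1(\Theta_Y(-\log C))=\bigoplus_{k\ge0}H^1(\mathcal T\otimes L^k)$. Hence
$$h^1(\Theta_Y)=\sum_{k\ge1}h^1(\mathcal T\otimes L^k)+O(e).\tag{6}$$

**Lemma 4.1.** $\dim\mathrm{Def}(X)\ge h^1(\Theta_Y)-6e^2+O(e)$.

*Proof.* The surface $Y$ is a cover of the blow-up of $\mathbf A^2$ at $0$. In coordinates $x$ and $\xi=y/x$, it is branched along $12e$ lines $\xi=\xi_i$. Replace these by the curves
$$\xi=\xi_i+\sum_{k=1}^mc_{ik}x^k,\qquad m\gg0.$$
Near the exceptional curve $\mathcal E$ they are smooth and disjoint. So the cover deforms with them, and it remains equal to $f$ over $\mathcal E$.

The bundle of functions of trace zero, twisted by $\mathcal O(-e\mathcal E)$, is trivial on $\mathcal E$. By the theorem on formal functions it is trivial in a neighbourhood of $\mathcal E$ in the family. The direct image of $\mathcal O(e\mathcal E)$ on $\mathbf A^2$ is $\mathcal O$. So the family blows down to a flat deformation of $X$, with parameters $c_{ik}$.

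We compute its Kodaira–Spencer map on $X-\{0\}$. In degree $k$, the differential of the projection gives an exact sequence
$$0\to\mathcal T\otimes L^k\to(L^{k+1})^{\oplus2}\to\mathcal N\to0$$
on $C$, where $\mathcal N$ has length $1$ at each ramification point. For fixed $k$, the classes of the $\partial/\partial c_{ik}$ are the images of a basis of $H^0(\mathcal N)$ in $H^1(\mathcal T\otimes L^k)$. The Kodaira–Spencer map therefore has rank at least
$$\sum_{k\ge1}\big(h^1(\mathcal T\otimes L^k)-2h^1(L^{k+1})\big).$$
The parameter space is smooth, so this is a lower bound for $\dim\mathrm{Def}(X)$. Now use (6) and $2p_g\le6e^2$. ∎

**Lemma 4.2.** *Every smoothing component of $\mathrm{Def}(X)$ has dimension at most $h^1(\Theta_Y)-\frac{48}7e^2+O(e)$.*

*Proof.* Take a smoothing which lies on the component. By [Lo] it occurs in a flat projective family $Z\to T$ whose special fibre $Z_0$ has no other singular point. By [G–L], the dimension $\beta$ of the component is the colength of $\Theta_{Z/T}|_{Z_0}$ in $\Theta_{Z_0}$. So $\beta=\chi(\Theta_{Z_0})-\chi(\Theta_{Z_t})$.

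Let $\pi:\tilde Z\to Z_0$ be the resolution given by $Y$. We have $\pi_*\Theta_{\tilde Z}=\Theta_{Z_0}$, because $H^0(\mathcal T\otimes L^k)=0$ for $k<0$. Hence
$$\chi(\Theta_{Z_0})=\chi(\Theta_{\tilde Z})+h^1(\Theta_Y),\qquad\chi(\mathcal O_{Z_t})=\chi(\mathcal O_{\tilde Z})+p_g.$$
On a smooth projective surface, $\chi(\Theta)=2\chi(\omega^2)-12\chi(\mathcal O)$. We get
$$\beta=h^1(\Theta_Y)+12p_g-2\big(\chi(\omega_{Z_t}^2)-\chi(\omega_{\tilde Z}^2)\big).\tag{7}$$

The sheaf $\omega_{Z/T}$ restricts to $\omega_{Z_0}$. Its reflexive square is flat over $T$, and restricts to a subsheaf of the reflexive square of $\omega_{Z_0}$. This subsheaf contains the image $\mathcal J$ of $\omega_{Z_0}\otimes\omega_{Z_0}$. Hence
$$\chi(\omega_{Z_t}^2)-\chi(\omega_{\tilde Z}^2)\ge\chi(\mathcal J)-\chi(\pi_*\omega_{\tilde Z}^2).$$

The right hand side can be computed on the cone. There the reflexive square is $\bigoplus_{m\in\mathbf Z}H^0(\omega_f^2\otimes L^m)$, and $\pi_*\omega_Y^2$ is the part with $m\ge-2$. In degree $m$, the module $\mathcal J$ contains the image of $H^0((\mathrm{Sym}^2E)(m))$. By (5), this image is everything for $m\ge-2$. So the right hand side is at least
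$$\sum_{m\le-3}\big(h^0((\mathrm{Sym}^2E)(m))-h^0(F(m))\big)=\frac{21}2(2e)^2-\frac{14}2\Big(\frac{12e}7\Big)^2+O(e)=\frac{150}7e^2+O(e).$$
Substitute this in (7), with $12p_g=36e^2+O(e)$. ∎

We can now answer the question raised in the Introduction.

**Theorem 4.3.** *The least multiplicity of a non-smoothable normal complex surface singularity is $7$.*

*Proof.* Since $48/7>6$, Lemmas 4.1 and 4.2 show that for large $e$ the space $\mathrm{Def}(X)$ has a component which is not a smoothing component. By Lemma 1.1, a general fibre over it has a non-smoothable singular point. This point is normal, of multiplicity at most $7$. Theorem 3.5 excludes all smaller multiplicities. ∎

*Remark 4.4.* The same computation can be made for covers of degree $6$, with $E=\mathcal O(e)^5$ and $F=\mathcal O(5e/3)^9$. The bounds of Lemmas 4.1 and 4.2 then both become $h^1(\Theta_Y)-5e^2+O(e)$. So in multiplicity $6$ the leading terms cancel exactly, and it is Theorem 3.5 that decides this borderline case.
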